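\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\title[Undecidability of cohomological rigidity]{Undecidability of cohomological rigidity and universality of toric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57S12, 14M25, 57R19, 03D35}
\keywords{toric manifolds, cohomological rigidity, diffeomorphism group, Hilbert's tenth problem}

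\begin{abstract}
Masuda and Suh asked whether the cohomology ring of a toric manifold determines its homeomorphism type. This is now known to be true for some toric manifolds and false for others. We prove that no algorithm separates the two cases, even for projective toric manifolds of one fixed, sufficiently large dimension.

We also prove a universality theorem for the toric structures on a fixed smooth manifold. For every system of Diophantine equations there is a closed simply connected manifold whose toric structures correspond bijectively to the integer solutions. The same holds for its quasitoric structures.
\end{abstract}

\maketitle

\section{Introduction}

By a toric manifold we mean a compact non-singular complex toric variety. The topological classification of these manifolds has been guided by a question of Masuda and Suh \cite[Problem 1]{MS}:

\begin{question}\label{q}
Does the integral cohomology ring of a toric manifold \(X\) determine \(X\) up to homeomorphism among all toric manifolds?
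\end{question}

We call \(X\) \emph{cohomologically rigid} if the answer for \(X\) is yes. Toric surfaces and \((\C P^1)^n\) are rigid, see \cite{MS}. The ring also determines the diffeomorphism type within several large families, such as Bott manifolds \cite{CHJ}, quasitoric manifolds over Pogorelov polytopes \cite{BEMPP} and toric Fano fourfolds \cite{Choi}. Wiemeler \cite{Wie} showed that for the more general torus manifolds even the homotopy type does not determine the homeomorphism type. Recently Fu, Gong, Ivanov and Li \cite{FGIL} found projective toric manifolds which are not rigid, in every complex dimension at least four.

This leaves the problem of describing the rigid toric manifolds. Our main theorem implies that there is no effective description.

\begin{theorem}[Theorem \ref{thm:rigid}]
From a polynomial \(f\in\Z[t_1,\dots,t_m]\) one can compute the fan of a projective toric manifold \(X_f\) with the following properties.
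\begin{enumerate}
\item If \(f\) has no integer zero, then every toric manifold with the cohomology ring of \(X_f\) is isomorphic to \(X_f\).
\item If \(f\) has an integer zero, then some projective toric manifold with the cohomology ring of \(X_f\) is not homotopy equivalent to \(X_f\).
\end{enumerate}
\end{theorem}

\begin{corollary}[Corollary \ref{cor:undec}]
For every sufficiently large \(n\), it is undecidable whether a projective toric manifold of complex dimension \(n\) is cohomologically rigid.
\end{corollary}

By contrast, two given closed simply connected manifolds of dimension at least five can be tested algorithmically for homeomorphism \cite{NW}. The undecidability noted for torus manifolds in \cite[Section 2]{Wie} comes from the fundamental group, which plays no role here.

Our second subject is the number of torus actions on a fixed manifold. Melvin \cite{Mel} counted the conjugacy classes of two-dimensional tori in the diffeomorphism groups of simply connected four-manifolds. Wiemeler \cite[Sections 7 and 8]{Wie} treated some six-manifolds, and proved that a torus manifold of dimension \(2n\geq 8\) always has infinitely many conjugacy classes of \(n\)-tori. He distinguishes these by fundamental groups of characteristic submanifolds, so his result does not count the actions whose orbit space is a polytope. We show that these actions can form an arbitrary Diophantine solution set.

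\begin{theorem}[Theorem \ref{thm:univ}]
For every finite system \(F\) of polynomial equations over \(\Z\) one can construct a closed simply connected smooth manifold \(M_F\) such that the integer solutions of \(F\) are in bijection with each of the following sets:
\begin{enumerate}
\item the isomorphism classes of toric manifolds diffeomorphic to \(M_F\),
\item the isomorphism classes of toric manifolds with cohomology ring \(H^*(M_F)\),
\item the conjugacy classes of those tori in \(\Diff(M_F)\) which make \(M_F\) a strongly quasitoric manifold in the sense of \cite{Wie}.
\end{enumerate}
\end{theorem}

The situation is different once a symplectic form is fixed. Then there are only finitely many toric structures \cite{McD}, and in the monotone case there is at most one \cite{Mono}.

Both theorems rest on a construction which records a prescribed collection of submanifolds in the cohomology ring of a blow-up. Every torus manifold with that ring is then forced to reproduce the collection. This allows us to list \emph{all} toric manifolds with a given ring, which is what a proof of rigidity requires.

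We use two ideas from elsewhere. The homotopy types in Section \ref{sec:rigid} are distinguished by the method of \cite{FGIL}. Reductions of topological problems to Hilbert's tenth problem appear in \cite{CKMVW,Man}. Universality theorems of a different kind are known for point configurations \cite{Mnev} and for toric vector bundles \cite{Pay}. Our manifolds have large dimension, and we obtain no information about small dimensions.

Throughout, cohomology has integer coefficients and ring homomorphisms are graded.

Section \ref{sec:frames} translates torus actions into algebra. Section \ref{sec:marks} contains the blow-up construction. The universality theorem is proved in Section \ref{sec:univ} and the theorem on rigidity in Section \ref{sec:rigid}. In Section \ref{sec:undec} we deduce undecidability in a fixed dimension.

\section{Frames of cohomology rings}\label{sec:frames}

We first describe the trace which a torus action leaves in the cohomology ring.

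Call a closed connected oriented smooth manifold \(Y\) \emph{admissible} if \(A=H^*(Y)\) is generated by \(H^2(Y)\). Then \(A\) is torsion-free. We put \(A_i=H^{2i}(Y)\) and give these elements degree \(i\). Let \(\dim Y=2d\) and \(b=\rank A_1\). The kernel \(I(A)\) of \(\Sym(A_1)\to A\) is generated in degrees at most \(d+1\).

For a family \((u_i)_{i\in V}\) and \(\sigma\subset V\) write \(u_\sigma=\prod_{i\in\sigma}u_i\). A \emph{frame} of \(A\) is a family of exactly \(d+b\) elements of \(A_1\) such that \(I(A)\) is generated by some of the \(u_\sigma\). We say that \(\sigma\) \emph{vanishes} if \(u_\sigma=0\) in \(A\). Two frames are \emph{equivalent} if they differ only by the indexing and by signs.

A torus manifold is a closed connected orientable \(2d\)-manifold with an effective smooth action of a \(d\)-torus \(T\) which has a fixed point. For an admissible torus manifold, the cohomology ring is the face ring of the nerve of the characteristic submanifolds, divided by the \(d\) linear forms given by the characteristic map \cite[Corollary 7.8]{MP}. Hence the dual classes \(u_i\) of the characteristic submanifolds form a frame. A set vanishes exactly when the corresponding submanifolds have empty intersection, and the linear relations among the \(u_i\) form the character lattice of \(T\).

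So the equivalence class of this frame determines the face poset and the characteristic map, up to an automorphism of \(T\). It determines a quasitoric manifold up to weakly equivariant homeomorphism \cite[Proposition 1.8]{DJ}. A quasitoric manifold is \emph{strongly quasitoric} if its orbit space is diffeomorphic to a simple polytope, as is the case for projective toric manifolds. Such a manifold is determined up to weakly equivariant diffeomorphism \cite[Corollary 5.7]{Wie}.

For a toric manifold \(X\) we always use the frame formed by the classes of the invariant prime divisors. With these signs it determines the fan. A \emph{sign vector} of \(X\) is an element \(\varepsilon\in\{\pm1\}^V\) such that \(\varepsilon_\sigma\) is the same for all maximal cones \(\sigma\).

\begin{lemma}\label{lem:fan}
Let \(X,X'\) be toric manifolds, and suppose that a ring isomorphism takes the frame of \(X'\) to one equivalent to the frame of \(X\). If all sign vectors of \(X\) are constant, then \(X'\cong X\).
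\end{lemma}
\begin{proof}
Let \((\varepsilon_iu_i)\) be the image of the frame of \(X'\). In both manifolds the product over a maximal cone is the class of a point. So \(\varepsilon\) is a sign vector, hence constant. The two frames therefore have the same linear relations and the same vanishing sets.
\end{proof}

Next we collect the counting arguments by which frames will be classified. The proof of the first lemma is the usual moving argument of toric geometry \cite{Dan}.

\begin{lemma}\label{lem:count}
Let \((u_i)_{i\in V}\) be a finite family in a finite-dimensional vector space \(U\) over a field, and let \(J\subset\Sym(U)\) be generated by some of the \(u_\sigma\). If \(\Sym(U)/J\) is finite-dimensional and non-zero in degree \(d\), then \(|V|\geq d+\dim U\).
\end{lemma}
\begin{proof}
If \(u_\sigma\notin J\), then the \(u_i\) with \(i\notin\sigma\) span \(U\). Otherwise a functional vanishing on them would give a surjection of \(\Sym(U)/J\) onto a polynomial ring in one variable. In particular \(|\sigma|\leq|V|-\dim U\), and the monomials in the \(u_i\) span the quotient.

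Choose a monomial of degree \(d\) outside \(J\) whose support \(\sigma\) is as large as possible. If it had a repeated factor, we could express one copy of this factor through the \(u_i\) with \(i\notin\sigma\) and enlarge the support. Hence \(|\sigma|=d\).
\end{proof}

\begin{lemma}\label{lem:coeff}
Let \(A\) be as above, let \(U\) be a lattice, and let \(\varphi:\Sym(U)\to A\) be surjective. Let \((u_i)_{i\in V}\) be a finite family in \(U\oplus\Z t\), and let \(J\subset\Sym(U)[t]\) be generated by some of the \(u_\sigma\). Assume that the coefficients of the elements of \(J\) generate \(\ker\varphi\). Then \(V'=\{i:u_i\in U\}\) has at least \(d+\rank U\) elements.

If equality holds, then the \(u_i\), \(i\in V'\), with \(\varphi(u_i)=0\) form a basis of \(U\cap\ker\varphi\). The images of the other \(u_i\), \(i\in V'\), form a frame of \(A\), and none of these images is divisible by two.
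\end{lemma}
\begin{proof}
All coefficients of a generator \(u_\sigma\) are multiples of \(u_{\sigma\cap V'}\), and the leading one is a non-zero integer multiple. Since \(A\) is torsion-free, these products \(u_{\sigma\cap V'}\) generate \(\ker\varphi\). So the members lying in \(\ker\varphi\) span \(U\cap\ker\varphi\), and there are at least \(\rank U-b\) of them. Products of the images of the others generate \(I(A)\). Reduce modulo two and discard the members which become zero. By Lemma \ref{lem:count}, at least \(d+b\) members remain. All assertions follow.
\end{proof}

\begin{lemma}\label{lem:power}
Let \((u_i)\) be a frame of \(A\). Suppose that \(A_1=U\oplus\Z t\) and \(A/(U)=\Z[t]/(t^\rho)\). Then there is a vanishing set of \(\rho\) members in each of which \(t\) occurs. If there is only one such set, then \(t\) has coefficient \(\pm1\) in its members.
\end{lemma}
\begin{proof}
The images in \(\Z[t]\) of the vanishing products generate the ideal \((t^\rho)\).
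\end{proof}

We write \(\cO(\ell)\) for the line bundle with first Chern class \(\ell\), and \(\PP(E)\) for the bundle of lines in \(E\). If \(E\) has rank \(r\) over \(Y\), and \(y\) is the first Chern class of the dual tautological bundle, then
\[
H^*(\PP(E))=A[y]/(G_E),\qquad G_E=\sum_i c_i(E)y^{r-i}.
\]

\begin{lemma}\label{lem:bundle}
If \(r\geq d+2\), then every frame of \(H^*(\PP(E))\) consists, up to signs, of a frame of \(A\) and of \(r\) classes \(y+\ell_j\) with \(\ell_j\in A_1\).
\end{lemma}
\begin{proof}
The frame has \(d+b+r\) members. By Lemma \ref{lem:power}, \(y\) occurs in at least \(r\) of them. The relations of degree less than \(r\) generate \(I(A)[y]\). Applying Lemma \ref{lem:coeff} to this ideal, we find at least \(d+b\) members without \(y\). So both bounds are attained, and the two lemmas give the claim.
\end{proof}

\section{Marked submanifolds}\label{sec:marks}

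This section introduces the construction behind all our examples.

Let \(Y\), \(A\), \(d\), \(b\) be as before. A \emph{mark} is a closed connected submanifold of \(Y\) with a complex normal bundle of positive rank, such that restriction in cohomology is surjective. Let \(Z_1,\dots,Z_k\) be marks. They may intersect or coincide. Denote by \(q_\alpha\) the complex codimension of \(Z_\alpha\), by \(\zeta_\alpha\in A\) its dual class, and by \(\fa_\alpha\) the kernel of \(A\to H^*(Z_\alpha)\). By Poincar\'e duality, \(\fa_\alpha\) is the annihilator of \(\zeta_\alpha\). We call \(Z_\alpha\) \emph{full} if \(\fa_\alpha\cap A_1=0\), and we let \(\Lambda\) be the set of indices of the marks which are not full.

Fix \(y\in A_1\) and an even integer \(N>k\). Put \(m_\alpha=N^\alpha y\). We assume:
\begin{enumerate}
\item[(M1)] \(k\geq d+2\).
\item[(M2)] There is a homomorphism \(\lambda:A_1\to\Z\) with \(\lambda(y)=1\) which vanishes on every \(\fa_\alpha\cap A_1\).
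\item[(M3)] If \(\alpha\in\Lambda\), \(\delta\in\fa_\alpha\cap A_1\) and \(\prod_{\beta\in\Lambda}(m_\beta-m_\alpha-\delta)=0\), then \(\delta=0\).
\end{enumerate}

Let \(W=\PP(\bigoplus_\alpha\cO(m_\alpha))\), so that \(H^*(W)=A[h]/(\prod_\alpha(h+m_\alpha))\). Place \(Z_\alpha\) in the section \(\PP(\cO(m_\alpha))\cong Y\), on which \(h=-m_\alpha\). This makes the marks disjoint. The normal bundle \(\cN_\alpha\) of \(Z_\alpha\) in \(W\) has rank \(\rho_\alpha=k-1+q_\alpha\geq k\). The \emph{marked blow-up} \(X\) is the blow-up of \(W\) along all the \(Z_\alpha\). Let \(e_\alpha\) be the dual classes of the exceptional divisors.

By the blow-up formula (\cite[Theorem 3.11]{Git}, \cite[Section 4.1]{DL}), the ring \(R=H^*(X)\) is generated over \(H^*(W)\) by the \(e_\alpha\), with relations
\begin{gather}
e_\alpha e_\beta=0\quad(\alpha\neq\beta),\qquad e_\alpha(h+m_\alpha)=0,\qquad e_\alpha\fa_\alpha=0,\label{eq:low}\\
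\sum_{j=1}^{\rho_\alpha}c_{\rho_\alpha-j}(\cN_\alpha)(-e_\alpha)^j+\zeta_\alpha\prod_{\beta\neq\alpha}(h+m_\beta)=0.\label{eq:high}
\end{gather}
Additively,
\begin{equation}\label{eq:sum}
R=H^*(W)\oplus\bigoplus_\alpha\bigoplus_{j=1}^{\rho_\alpha-1}(A/\fa_\alpha)e_\alpha^j.
\end{equation}

Let \((v_i)_{i\in V_0}\) be a frame of \(A\), and let \(\tau_1,\dots,\tau_k\) be subsets of \(V_0\). Let \(H=\{1,\dots,k\}\), regarded as disjoint from \(V_0\). Put
\[
\bar u_i=v_i\quad(i\in V_0),\qquad \bar u_\beta=h+m_\beta\quad(\beta\in H),\qquad T_\alpha=\tau_\alpha\cup(H-\{\alpha\}).
\]

\begin{theorem}\label{thm:marks}
For every frame of \(R\) there are a frame \((v_i)_{i\in V_0}\) of \(A\), subsets \(\tau_\alpha\subset V_0\) with \(v_{\tau_\alpha}=\pm\zeta_\alpha\), and signs \(\varepsilon_{i\alpha}\), such that the given frame is equivalent to
\begin{equation}\label{eq:frame}
e_1,\dots,e_k,\qquad \bar u_i-\sum_{\alpha:\,i\in T_\alpha}\varepsilon_{i\alpha}e_\alpha\quad(i\in V_0\cup H).
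\end{equation}
Moreover, \(\sum_{i\in T_\alpha}\varepsilon_{i\alpha}\bar u_i\) restricts to \(c_1(\cN_\alpha)\) on \(Z_\alpha\).
\end{theorem}

We call \((v_i)\) the \emph{underlying frame}.

\begin{proof}
The given frame \((u_i)_{i\in V}\) has \((d+k-1)+(b+1+k)=d+b+2k\) members. Let \(I'\) be the ideal generated by the elements of \(I(R)\) of degree less than \(k\). It is generated by some of the \(u_\sigma\). By (M1), it is also generated by \(I(A)\) and the relations \eqref{eq:low}. Write \(\langle e\rangle\) for the lattice spanned by the \(e_\alpha\).

\emph{Step 1: the three kinds of members.}
We have \(R/(A_1,\langle e\rangle)=\Z[h]/(h^k)\). By Lemma \ref{lem:power}, \(h\) occurs in at least \(k\) members. Regard the elements of \(I'\) as polynomials in \(h\). Their coefficients generate the kernel of the map \(\Sym(A_1\oplus\langle e\rangle)\to A\) which kills \(\langle e\rangle\). By Lemma \ref{lem:coeff}, at least \(d+b+k\) members are free of \(h\). So both bounds are attained. After changing signs, the frame consists of
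\begin{itemize}
\item \(k\) members in \(h+A_1+\langle e\rangle\), whose product vanishes,
\item \(k\) members which form a basis of \(\langle e\rangle\),
\item \(d+b\) members in \(A_1+\langle e\rangle\), whose components \(v_i\in A_1\) form a frame of \(A\).
\end{itemize}
Let \(V_0\) index the members of the third kind.

\emph{Step 2: the exceptional classes.}
Every quadratic element of \(I'\) has the form \(he+(\text{terms without }h)\) with \(e\in\langle e\rangle\), and every \(e\) occurs. The quadratic part of \(I'\) is spanned by vanishing products of two members. Hence, for every member \(u\) of the second kind, there is a member \(u'\in h+a+\langle e\rangle\), with \(a\in A_1\), such that \(uu'=0\).

Suppose that \(e_\alpha\) occurs in \(u\). The homomorphism
\[
\varphi_\alpha:\Sym(R_1)\to(A/\fa_\alpha)[e_\alpha],\qquad h\mapsto-m_\alpha,\quad e_\beta\mapsto0\ \ (\beta\neq\alpha),
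\]
kills \(I'\) and takes \(u\) to a non-zero-divisor. So \(\varphi_\alpha(u')=0\). This means that \(e_\alpha\) does not occur in \(u'\) and that \(a-m_\alpha\in\fa_\alpha\). By (M2), \(\lambda(a)=N^\alpha\). Thus \(u'\) determines \(\alpha\), and only one \(e_\alpha\) occurs in \(u\).

Up to sign, the members of the second kind are therefore \(e_1,\dots,e_k\). Those of the first kind can be indexed by \(H\) so that
\[
u_\alpha\in h+m_\alpha+\delta_\alpha+\sum_{\beta\neq\alpha}\Z e_\beta,\qquad\delta_\alpha\in\fa_\alpha\cap A_1.
\]

\emph{Step 3: the \(\delta_\alpha\) are zero.}
Each \(e_\alpha\) occurs in fewer than \(\rho_\alpha\) factors of \(u_H\). So the first component of \(u_H\) in \eqref{eq:sum} is \(\prod_\beta(h+m_\beta+\delta_\beta)\). Since \(u_H=0\), this polynomial equals \(\prod_\beta(h+m_\beta)\) in \(A[h]\). For \(\beta\notin\Lambda\) we have \(\delta_\beta=0\), and we cancel these factors. For \(\alpha\in\Lambda\) we then substitute \(h=-m_\alpha-\delta_\alpha\). Condition (M3) gives \(\delta_\alpha=0\).

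\emph{Step 4: the members in which \(e_\alpha\) occurs.}
Let \(V_\alpha\) be the set of these members. Regard the elements of \(I'\) as polynomials in \(e_\alpha\). Their coefficients generate the kernel of \(\varphi_\alpha\) on the polynomial ring in the other \(b+k\) variables. Lemma \ref{lem:coeff}, applied to \(A/\fa_\alpha\), gives
\[
|V-V_\alpha|\geq d-q_\alpha+b+k,\qquad\text{that is,}\qquad|V_\alpha|\leq\rho_\alpha+1.
\]
The quotient of \(R\) by those other variables is \(\Z[e_\alpha]/(e_\alpha^{\rho_\alpha})\). By Lemma \ref{lem:power}, \(V_\alpha\) contains a vanishing set \(T_\alpha\) of size \(\rho_\alpha\). No such set contains the member \(e_\alpha\). For otherwise, by \eqref{eq:high}, the first component of its product would be a non-zero multiple of \(\zeta_\alpha\prod_{\beta\neq\alpha}(h+m_\beta)\). Hence \(V_\alpha\) consists of \(T_\alpha\) and the member \(e_\alpha\). It follows that \(e_\alpha\) has coefficient \(\pm1\) in the members of \(T_\alpha\), and that equality holds in Lemma \ref{lem:coeff}.

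Let \(\beta\in H-\{\alpha\}\). If \(e_\alpha\) did not occur in \(u_\beta\), then \(\varphi_\alpha(u_\beta)=(N^\beta-N^\alpha)y\) would be divisible by two, and non-zero by (M2). This contradicts Lemma \ref{lem:coeff}. So \(T_\alpha=\tau_\alpha\cup(H-\{\alpha\})\) with \(\tau_\alpha\subset V_0\), and the frame has the form \eqref{eq:frame}.

\emph{Step 5: the relation \(u_{T_\alpha}=0\).}
For \(\beta\neq\alpha\), the index \(\alpha\in H\) lies in \(T_\beta-T_\alpha\). So \(e_\beta\) occurs in fewer than \(\rho_\beta\) factors of \(u_{T_\alpha}\). Expand this product and use \eqref{eq:high}. Its first component is
\[
(v_{\tau_\alpha}\pm\zeta_\alpha)\prod_{\beta\neq\alpha}(h+m_\beta).
\]
Its coefficient of \(e_\alpha^{\rho_\alpha-1}\) is, up to sign, \(\sum_{i\in T_\alpha}\varepsilon_{i\alpha}\bar u_i|_{Z_\alpha}-c_1(\cN_\alpha)\). Both are zero, which proves the remaining assertions.
\end{proof}

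Three lemmas complete the theorem. The first one controls automorphisms.

\begin{lemma}\label{lem:aut}
Every automorphism \(g\) of \(R\) preserves \(A\) and satisfies \(g(e_\alpha)=\pm e_\alpha\) and \(g(\zeta_\alpha)=\pm\zeta_\alpha\) for all \(\alpha\).
\end{lemma}
\begin{proof}
The map \(g\) acts on \(R'=\Sym(R_1)/I'\). The elements of \(A_1\) are nilpotent in \(R'\), and
\[
R'/(A_1)=\Z[h,e_1,\dots,e_k]/(he_\alpha,\ e_\alpha e_\beta\ (\alpha\neq\beta))
\]
is the reduced ring of the coordinate axes. So \(g(A_1)=A_1\), and \(g\) permutes \(h,e_1,\dots,e_k\) up to signs and modulo \(A_1\). A power of an element of \(h+A_1\) annihilates no non-zero element of \(A\) in \(R'\). The \((d+1)\)-st power of an element of \(e_\alpha+A_1\) annihilates \(\fa_\alpha\neq0\). Hence \(h\) is not exchanged with any \(e_\alpha\).

After multiplying \(g\) by \(-1\) in degree one if necessary, we have \(g(h)=h+a_0\) and \(g(e_\alpha)=\pm e_{\pi(\alpha)}+a_\alpha\), with \(a_0,a_\alpha\in A_1\) and a permutation \(\pi\). Apply \(g\) to \(e_\alpha(h+m_\alpha)=0\). Modulo \(\langle e\rangle\) we get \(a_\alpha=0\). It then follows that
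\[
a_0+N^\alpha g(y)-N^{\pi(\alpha)}y\in\fa_{\pi(\alpha)}.
\]
Applying \(\lambda\), we see that \(N^\alpha\mapsto N^{\pi(\alpha)}\) is an affine map. The gaps in the sequence \(N,\dots,N^k\) increase strictly and \(k\geq3\), so \(\pi\) is the identity.

Finally, \(g\) preserves \(\fa_\alpha\), which is the annihilator of \(e_\alpha\) in \(A\). By Poincar\'e duality, the annihilator of \(\fa_\alpha\) in \(A_{q_\alpha}\) has rank one. It contains \(\zeta_\alpha\).
\end{proof}

A \emph{toric model} of the marks is a projective toric manifold \(Y'\), with an identification \(H^*(Y')=A\), and with invariant submanifolds \(Z'_\alpha\) which have the same dual classes and normal Chern classes as the \(Z_\alpha\). Its marked blow-up \(X'\) is a projective toric manifold, and \eqref{eq:low}, \eqref{eq:high} identify \(H^*(X')\) with \(R\). The frame of \(X'\) is \eqref{eq:frame} with all \(\varepsilon_{i\alpha}=1\), where \((v_i)\) is the frame of \(Y'\) and \(\tau_\alpha\) is the cone of \(Z'_\alpha\).

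\begin{lemma}\label{lem:signs}
Suppose that the \(\tau_\alpha\) and, up to signs, the \(v_i\) in Theorem \ref{thm:marks} are those of a toric model. Give the \(v_i\) the signs of the model. Assume, for every \(\alpha\), that \(N>\sum_{i\in\tau_\alpha}|\lambda(v_i)|\) and that no non-empty subfamily of \((v_i)_{i\in\tau_\alpha}\) has its sum in \(\fa_\alpha\). Then the given frame of \(R\) is equivalent to the frame of \(X'\).
\end{lemma}
\begin{proof}
In the model, \(c_1(\cN_\alpha)\) is the restriction of \(\sum_{i\in T_\alpha}\bar u_i\). So the \(\bar u_i\) with \(\varepsilon_{i\alpha}=-1\) have sum zero on \(Z_\alpha\). Let \(\Phi\) be the set of those of these indices which lie in \(H\). Applying \(\lambda\) shows that \(\sum_{\beta\in\Phi}N^\beta-|\Phi|N^\alpha\) has absolute value less than \(N\). Being a multiple of \(N\), it is zero. Since \(\alpha\notin\Phi\) and \(|\Phi|<N\), uniqueness of expansions in base \(N\) gives \(\Phi=\emptyset\). The second assumption now shows that no sign is \(-1\).
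\end{proof}

\begin{lemma}\label{lem:signvec}
Suppose that no point lies in all marks of a toric model. Then every sign vector of \(X'\), or its negative, equals \(1\) on \(H\), on the \(\tau_\alpha\) and on the exceptional divisors, and restricts to a sign vector of \(Y'\).
\end{lemma}
\begin{proof}
The maximal cones of the projective bundle are the sets \(\sigma\cup(H-\{\alpha\})\), where \(\sigma\) is a maximal cone of \(Y'\). If \(\tau_\alpha\not\subset\sigma\), this is also a cone of \(X'\). Otherwise it is replaced by the cones in which one element of \(T_\alpha\) is exchanged for \(e_\alpha\). So a sign vector \(\varepsilon\) is constant on each \(T_\alpha\). Any two \(T_\alpha\) meet, so we may assume that \(\varepsilon=1\) on all of them.

For every \(\sigma\) there is an \(\alpha\) with \(\tau_\alpha\not\subset\sigma\). Hence \(\varepsilon_\sigma\) is the common value of \(\varepsilon\) on the maximal cones of \(X'\). The subdivided cones then show that \(\varepsilon=1\) on each \(e_\alpha\).
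\end{proof}

\section{Toric structures and Diophantine equations}\label{sec:univ}

The goal of this section is the universality theorem, in the following precise form.

\begin{theorem}\label{thm:univ}
From a finite system \(F\) of polynomial equations over \(\Z\) one can effectively construct a simply connected admissible manifold \(M_F\), and from each integer solution \(t\) a projective toric manifold \(X_t\), such that:
\begin{enumerate}
\item Every \(X_t\) is diffeomorphic to \(M_F\).
\item Every torus manifold with cohomology ring \(H^*(M_F)\) has, up to isomorphism, the face poset and characteristic map of \(X_t\) for exactly one \(t\).
\item Every toric manifold with this ring is isomorphic to \(X_t\) for exactly one \(t\).
\end{enumerate}
\end{theorem}

Two tori in \(\Diff(M_F)\) are conjugate exactly when their actions are weakly equivariantly diffeomorphic. So the statement in the introduction follows from this theorem and the facts recalled in Section \ref{sec:frames}.

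We begin by bringing \(F\) into a form which Chern classes can express. A \emph{block system} has unknown vectors \((a_j,b_j)\in\Z^2\), \(1\leq j\leq r\). It consists of non-empty subsets \(J\subset\{1,\dots,r\}\), called blocks, each with a value \((a_J,b_J,p_J)\in\Z^3\). Its equations are
\[
\sum_{j\in J}a_j=a_J,\qquad\sum_{j\in J}b_j=b_J,\qquad\sum_{j\in J}a_jb_j=p_J.
\]
We require that some of the blocks partition \(\{1,\dots,r\}\), that only the identity permutation preserves every block, and that \(p_J=a_Jb_J\) if \(|J|=1\).

\begin{lemma}\label{lem:blocks}
From \(F\) one can compute a block system and a bijection between the solutions of the two systems, under which each unknown of \(F\) is one of the \(a_j\).
\end{lemma}
\begin{proof}
We introduce new unknowns for monomials. Without changing the solution set, we may then assume that every equation has the form \(tt'=t''\) or \(\sum\pm t_i=c\), with repetitions allowed.

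A block \(\{j,j'\}\) with value \((1,2\beta,\beta)\) implies \((a_j-a_{j'})(b_j-b_{j'})=0\), and the first factor is odd. So its solutions are the pairs \((s,\beta),(1-s,\beta)\) with \(s\in\Z\). Likewise the value \((2\beta,1,\beta)\) gives the pairs \((\beta,s'),(\beta,1-s')\). For each unknown \(t\) we take six disjoint pairs, one of each type for \(\beta=-1,0,1\). Denote their parameters by \(s_\beta\) and \(s'_\beta\).

A \emph{copy} of the vector \(j\) of a pair \(\{j,j'\}\) is a new index \(j''\), together with a block \(\{j'',j'\}\) which has the value of the pair. This forces the vectors \(j''\) and \(j\) to agree. In each of the following blocks we use new copies of the listed vectors.

The block
\[
(s_1,1),\ (s_{-1},-1),\ (1-s_0,0),\ (1-s_0,0)\qquad\text{with value }(2,0,0)
\]
says that \(s_1=s_{-1}=s_0\). The transposed block says that \(s'_1=s'_{-1}=s'_0\). Given these, the block
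\[
(s_1,1),\ (1-s_0,0),\ (1,1-s'_1),\ (0,s'_0)\qquad\text{with value }(2,2,1)
\]
says that all six parameters agree. We identify their common value with \(t\).

For an equation \(\sum\pm t_i=c\) with \(l\) minus signs, take \((t_i,0)\) for each plus sign and \((1-t_i,0)\) for each minus sign, with value \((c+l,0,0)\). For an equation \(tt'=t''\), take a further unknown vector \((a,b)\) and the block
\[
(a,b),\ (1-t,0),\ (0,1-t'),\ (1-t'',1),\ (t'',0)\qquad\text{with value }(2,2,1).
\]
It says that \(a=t\), \(b=t'\) and \(ab=t''\).

This gives the bijection. The original pairs and the blocks just listed partition the indices. Every original pair has a copied vector. So a permutation preserving all blocks fixes both elements of each original pair, then all copies, and then the vectors \((a,b)\).
\end{proof}

Let \(r_0\) be the number of indices of this system. We append \emph{constant indices}, each forming a block by itself with a value \((a,0,0)\). This does not change the solution set. Unless stated otherwise, \(a=0\). We append enough of them that the total number \(r\) of indices is at least \(2r_0+6\). In particular \(r\geq9\), and every block has at most \(r-2\) elements. The indices may be numbered in any order.

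Let \(S\) be the blow-up of \(\C P^1\times\C P^1\) at \((0,0)\) and \((\infty,\infty)\). A basis of \(H^2(S)\) is given by the classes \(x,z\) of the two rulings and the exceptional curves \(L_1,L_2\). The six invariant curves have self-intersection \(-1\) and classes \(L_i\), \(x-L_i\), \(z-L_i\). Fix an integer \(Q\geq2\). To a solution \(t\) we assign
\[
\ell_j(t)=a_jx+b_jz+Q^j(L_1+L_2),\qquad E_t=\bigoplus_{j=1}^r\cO(\ell_j(t)).
\]
Note that \(\ell_j(t)^2=2(a_jb_j-Q^{2j})\).

Complex vector bundles of a given rank at least two on \(S\) are classified by \(c_1\) and \(c_2\), and all values occur. So for each block \(J\) there is a unique bundle \(E_J\) of rank \(|J|\) with
\[
c_1=a_Jx+b_Jz+\sum_{j\in J}Q^j(L_1+L_2),\qquad c_1^2-2c_2=2\Big(p_J-\sum_{j\in J}Q^{2j}\Big).
\]
Here we use that \(c_1^2\) is even, and that \(p_J=a_Jb_J\) if \(|J|=1\). Let \(E\) be the sum of the \(E_J\) over the blocks of the partition. We define \emph{standard marks} in \(\PP(E)\):
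\begin{enumerate}
\item[(a)] For each invariant curve \(D\subset S\), take \(\PP(E|_D)\). Its class is \(D\).
\item[(b)] For \(i=1,2\) and each non-constant index \(j\), choose a splitting of \(E|_{L_i}\) into a line bundle of degree \(-Q^j\) and a bundle \(E'\), and take \(\PP(E')\). Its class is \(L_i(y+Q^jL_i)\).
\item[(c)] For each block \(J\), choose a splitting \(E\cong E_J\oplus E'\) and take \(\PP(E')\). Its class is \(G_{E_J}\).
\end{enumerate}
These are defined whether or not \(F\) is solvable. Each contains a line in a fibre, and those of type (c) are full. For every solution \(t\) we have \(E_J\cong\bigoplus_{j\in J}\cO(\ell_j(t))\). So \(\PP(E_t)\), with its coordinate subbundles, is a toric model.

The next lemma includes an auxiliary factor \(P\), which is needed in Section \ref{sec:rigid}.

\begin{lemma}\label{lem:decode}
Let \(P\) be admissible of real dimension at most ten, and let \(A=H^*(\PP(E)\times P)\).
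\begin{enumerate}
\item Let \((v_i)\) be a frame of \(A\) such that the class of every standard mark has the form \(\pm v_\tau\). Then, up to signs, it consists of the classes \(y+\ell_j(t)\) for a unique solution \(t\), and of a frame of \(H^*(S\times P)\) which contains the six curves of \(S\). If the members of the latter are distinct up to sign, the sets \(\tau\) are unique.
\item An automorphism of \(A\) which preserves the class of each standard mark up to sign restricts to \(\pm\mathrm{id}\) on \(H^2(\PP(E))\).
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:bundle}, the frame consists of a frame of \(H^*(S\times P)\) and of \(r\) classes \(y+\ell'\). By the marks (a), it contains the six curves. Products of fewer than \(r\) members can be compared as polynomials in \(y\).

So the class of a mark (b) must be \(L_i(y+\ell')\), where \(\ell'\) lies in \(H^2(S)\) and has \(L_i\)-coefficient \(Q^j\). For a constant index \(j\), the mark (c) supplies such a member. We can therefore number the \(\ell'\) so that
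\[
\ell'_j=a_jx+b_jz+Q^jL_1+Q^{\pi(j)}L_2
\]
for some integers \(a_j,b_j\) and a permutation \(\pi\).

For each block \(J\) there is a set \(J'\) with \(G_{E_J}=\prod_{j\in J'}(y+\ell'_j)\). The coefficient of \(L_1\) in \(c_1(E_J)\) gives \(J'=J\), and that of \(L_2\) gives \(\pi(J)=J\). Hence \(\pi\) is the identity. The remaining equalities of Chern classes are exactly the equations of the block system. The argument also shows that the sets \(\tau\) are unique under the stated condition. This proves (1).

For (2), the only linear relation among \(L_1\), \(x-L_1\), \(L_2\), \(x-L_2\) involves all four classes, and the same holds with \(z\) in place of \(x\). So the automorphism multiplies all six curves by one sign. It preserves up to sign the classes \(y+\ell_j\) and \(y+\ell_{j'}\) of two constant indices. Their difference is a non-zero element of \(H^2(S)\), so these signs are the same again.
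\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Take \(Y=\PP(E)\) with the standard marks and the class \(y\). Repeat a mark of type (c) until (M1) holds. Then \(N>k>r\). Condition (M2) holds with \(\lambda\) the degree on a line in a fibre. In (M3) we have \(\delta\in\ker\lambda=H^2(S)\). The product there is a polynomial in \(y\) of degree at most \(|\Lambda|-1<r\), and the coefficient of \(y^{|\Lambda|-1}\) is a non-zero integer multiple of \(\delta\). So (M3) holds. Let \(M_F\) be the marked blow-up, and let \(X_t\) be that of the model \(\PP(E_t)\).

To prove (1), identify \(E_t\) with \(E\). For a mark of type (b) or (c), the two splittings have isomorphic summands. So they differ by an automorphism of \(E|_{L_i}\) or of \(E\). This automorphism is homotopic to the identity, because the base has cells only in dimensions \(0,2,4\), and \(\pi_0\), \(\pi_2\), \(\pi_4\) of \(U(r)\) vanish. Thus corresponding marks are isotopic in \(Y\), together with their complex normal structures. In \(W\) these isotopies take place in disjoint sections, so they extend to one ambient isotopy. Hence the blow-ups are diffeomorphic.

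Now take any frame of \(H^*(M_F)\). By Theorem \ref{thm:marks} and Lemma \ref{lem:decode}, its underlying frame and the sets \(\tau_\alpha\) are those of some model \(\PP(E_t)\). Lemma \ref{lem:signs} applies. Indeed, \(\lambda\) is \(1\) on each \(y+\ell_j(t)\) and \(0\) on \(H^2(S)\), and the only other member of a set \(\tau_\alpha\) is a curve of self-intersection \(-1\). So the frame is equivalent to that of \(X_t\).

Suppose that an automorphism takes the frame of \(X_t\) to one equivalent to the frame of \(X_{t'}\). By Lemma \ref{lem:aut} it does the same for the underlying frames. By Lemma \ref{lem:decode}(2), \(t=t'\). This proves (2).

The marks over \(L_1\) and \(L_2\) are disjoint, and every member of the frame of \(\PP(E_t)\) lies in some \(\tau_\alpha\). By Lemma \ref{lem:signvec}, all sign vectors of \(X_t\) are constant. So Lemma \ref{lem:fan} gives the existence of \(t\) in (3). Uniqueness follows from (2), because isomorphic toric manifolds have isomorphic fans \cite[Proposition 3.1]{MS}.
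\end{proof}

\section{Rigid and non-rigid toric manifolds}\label{sec:rigid}

We now come to the main theorem.

\begin{theorem}\label{thm:rigid}
From \(f\in\Z[t_1,\dots,t_m]\) one can compute the fan of a projective toric manifold \(X_f\) such that:
\begin{enumerate}
\item If \(f\) has no integer zero, then every toric manifold with cohomology ring \(H^*(X_f)\) is isomorphic to \(X_f\), and every quasitoric manifold with this ring is weakly equivariantly homeomorphic to \(X_f\).
\item If \(f\) has an integer zero, then there is a projective toric manifold with this ring which is not homotopy equivalent to \(X_f\).
\end{enumerate}
\end{theorem}

We shall use two \(\C P^1\)-bundles \(P_0,P_1\) with the same cohomology ring, and arrange that \(P_1\) is available only in the presence of a zero of \(f\). Pairs of bundles of this kind, and the use of Rokhlin's theorem in the next lemma, are due to Fu, Gong, Ivanov and Li \cite{FGIL}. Their toric base also has second Betti number four. We write out an example because we need properties (2) and (3).

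\begin{lemma}\label{lem:base}
There are a projective toric threefold \(B\), classes \(\mu,\nu\in H^2(B)\) and an invariant curve \(C_0\subset B\) such that:
\begin{enumerate}
\item \(\mu\nu=0\), but \(\cO(\mu)\oplus\cO(\nu)\) has no nowhere vanishing continuous section.
\item The only solutions of \(\delta^2=(\mu+\nu)^2\) in \(H^2(B)\) are \(\pm\mu\pm\nu\).
\item The normal line bundles of \(C_0\) have degrees \(-1\) and \(0\), and \(\mu\cdot C_0=-4\), \(\nu\cdot C_0=-5\).
\end{enumerate}
\end{lemma}
\begin{proof}
Take a fixed point and the opposite invariant line in \(\C P^2\). Let \(B\) be the blow-up of \(\C P^2\times\C P^1\) along \(\text{point}\times\C P^1\) and \(\text{line}\times\{0\}\). Let \(\xi_1,\xi_2\) be the hyperplane classes of the factors, and \(\xi_3,\xi_4\) the exceptional classes. The frame is
\[
\xi_1-\xi_3,\quad\xi_1-\xi_3,\quad\xi_1-\xi_4,\quad\xi_2-\xi_4,\quad\xi_2,\quad\xi_3,\quad\xi_4.
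\]
The quadratic relations are
\[
\xi_2^2=\xi_1\xi_3=\xi_2\xi_4=\xi_3\xi_4=0,\qquad\xi_3^2=-\xi_1^2,\qquad\xi_4^2=\xi_1\xi_4-\xi_1\xi_2.
\]
The basis of \(H^4(B)\) dual to \(\xi_1,\dots,\xi_4\) is \(\xi_1\xi_2\), \(\xi_1^2\), \(-\xi_2\xi_3\), \(-\xi_1\xi_4\). The product of \(\sum p_i\xi_i\) and \(\sum q_i\xi_i\) is
\begin{multline*}
(p_1q_1-p_3q_3)\xi_1^2+(p_1q_2+p_2q_1-p_4q_4)\xi_1\xi_2\\
+(p_2q_3+p_3q_2)\xi_2\xi_3+(p_1q_4+p_4q_1+p_4q_4)\xi_1\xi_4.
\end{multline*}
In these coordinates put \(\mu=(5,8,4,-3)\) and \(\nu=(4,-10,5,6)\). Then \(\mu\nu=0\) and \(\mu^3=108\). The class \(\mu+\nu=(9,-2,9,3)\) is congruent to \(c_1(B)=(3,2,-1,-1)\) modulo two. The first Pontrjagin class of \(B\) is the sum of the squares of the frame, which is \(\xi_1\xi_4-3\xi_1\xi_2\). Its product with \(\mu\) is \(-12\).

Suppose that there is a section as in (1). We may assume that its first component is smooth and transverse to zero, with zero set \(K\). The second component trivializes \(\cO(\nu)|_K\). Since \(w_2(K)\) is the reduction of \(\nu|_K\), the four-manifold \(K\) is spin. Its signature is \((-12-108)/3=-40\). This contradicts Rokhlin's theorem, by which it is divisible by \(16\).

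For \(\delta=\sum p_i\xi_i\), the equation in (2) reads
\[
p_1^2=p_3^2,\qquad p_2p_3=-18,\qquad p_4^2=45+2p_1p_2,\qquad p_4(2p_1+p_4)=63.
\]
So \(p_1p_2=\pm18\) and \(p_4\in\{\pm3,\pm9\}\). Since \(p_4\) determines \(\delta\), there are at most four solutions. This proves (2).

For (3), take an invariant fibre of the first exceptional divisor. The class \(\xi_3\) has degree \(-1\) on it, and the other \(\xi_i\) have degree zero.
\end{proof}

Let \(B'\) be the blow-up of \(B\times\C P^1\) at all fixed points. The squares of the exceptional classes form a basis of a complement of \(H^4(B\times\C P^1)\) in \(H^4(B')\). It follows that the invariant divisors of \(B'\) have non-zero squares. Their classes are distinct up to sign, since an invariant divisor of \(B\times\C P^1\) is determined by its fixed points.

Let \(C\subset B'\) be the strict transform of \(C_0\times\{0\}\). Its normal degrees are \(-3,-2,-2\), so it is the only invariant curve in its class. Let \(\Theta\) be one of the two exceptional divisors which meet \(C\), and let \(\theta\) be its class. Put \(\hat\nu=\nu+5\theta\). Then
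\[
\mu\hat\nu=0,\qquad\hat\nu\cdot C=0,\qquad\mu|_\Theta=0.
\]
The toric manifolds
\[
P_0=\PP(\cO\oplus\cO(\mu+\hat\nu)),\qquad P_1=\PP(\cO(\mu)\oplus\cO(\hat\nu))
\]
over \(B'\) both have the ring \(H^*(B')[w]/(w^2+(\mu+\hat\nu)w)\). The two invariant sections have the classes \(w,\ w+\mu+\hat\nu\) in \(P_0\), and \(w+\mu,\ w+\hat\nu\) in \(P_1\).

In \(P_0\), lift \(C\) to the section \(w+\mu+\hat\nu\) and \(\Theta\) to the section \(w\). In \(P_1\), lift both to the section \(w+\mu\). Call the lifts \(C^s,\Theta^s\subset P_s\). Their dual classes \([C](w+\mu)\) and \(\theta w\), and their normal Chern classes, do not depend on \(s\). But
\begin{equation}\label{eq:meet}
C^0\cap\Theta^0=\emptyset,\qquad C^1\cap\Theta^1\neq\emptyset.
\end{equation}

Let \(F\) be the system
\begin{equation}\label{eq:system}
t_0(t_0-1)=0,\qquad(t_0-1)t_i=0\quad(1\leq i\leq m),\qquad t_0f(t_1,\dots,t_m)=0.
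\end{equation}
We use only that \(F\) has a known solution with \(t_0=0\), denoted by \(0\), and that all other solutions have \(t_0=1\) and correspond to the zeros of \(f\).

Form the block system of \(F\). Append enough constant indices that \(r\) exceeds \(2r_0+6\) by more than the number of invariant divisors of \(B'\). Number the indices so that \(a_r=t_0\) and so that \(1\) is a constant index. Choose \(Q\geq2\) larger than all \(a_j\), \(j\neq1\), of the solution \(0\). Put \(\kappa=Q^r+1\), and give the constant index \(1\) the value \(a_1=\kappa-Q\).

Let \(\Gamma\subset S\) be the invariant curve of class \(z-L_1\). It meets \(L_1\), and \(\ell_j(t)\cdot\Gamma=a_j+Q^j\). Our choices give
\begin{equation}\label{eq:kappa}
\ell_1(t)\cdot\Gamma=\kappa,\qquad\ell_j(0)\cdot\Gamma<\kappa\ \ (j\neq1),\qquad\ell_r(t)\cdot\Gamma=\kappa\ \ (t\neq0).
\end{equation}

For a solution \(t\) and \(s\in\{0,1\}\), let \(Y_{t,s}=\PP(E_t)\times P_s\). As the first mark we take
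\[
Z_1=\PP\Big(\bigoplus_{j\neq r}\cO(\ell_j(t))|_{L_1}\Big)\times C^s.
\]
The other marks are the preimages of the invariant divisors of \(B'\) and the products of the standard marks with \(P_s\). We repeat one of type (c) until (M1) holds. Conditions (M2) and (M3) hold as in Section \ref{sec:univ}, because every mark contains a line in a fibre of \(\PP(E_t)\) and at most \(r\) marks are not full.

All the \(Y_{t,s}\) are toric models of the same marks. So their marked blow-ups \(X_{t,s}\) have a common ring \(R\).

\begin{lemma}\label{lem:first}
Every frame of \(R\) is equivalent to that of some \(X_{t,s}\). All sign vectors of \(X_{t,s}\) are constant.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:marks} and Lemma \ref{lem:decode}, the underlying frame consists of the classes \(y+\ell_j(t)\), the divisors of \(S\times B'\), and two further members in \(H^2(S\times P_0)\). By Lemma \ref{lem:power}, these two are \(w+a\) and \(w+a'\) up to sign, with \(a,a'\in H^2(S\times B')\), and their product is zero. Hence
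\[
a+a'=\mu+\hat\nu,\qquad(a-a')^2=(\mu+\nu)^2+25\theta^2.
\]
By Lemma \ref{lem:base}, the component of \(a-a'\) in \(H^2(B)\) is \(\pm\mu\pm\nu\). The mixed terms show that its components in \(H^2(S)\) and \(H^2(\C P^1)\) are zero. Its exceptional part is \(\pm5\theta\). So \(\{a,a'\}\) is one of
\[
\{0,\mu+\hat\nu\},\qquad\{\mu,\hat\nu\},\qquad\{5\theta,\mu+\nu\},\qquad\{\mu+5\theta,\nu\}.
\]
The degrees on \(C\) are \(\{0,-4\}\), \(\{-4,0\}\), \(\{5,-9\}\) and \(\{1,-5\}\).

The class \(\zeta_1=L_1[C](y+\ell_r(t))(w+\mu)\) is, up to sign, a product of members. We compare coefficients in \(y\) and \(w\). The factors must be the divisors containing \(L_1\times C\), the member \(y+\ell_r(t)\), and a member \(w+a\) with \(a\cdot C=-4\). This excludes the last two cases and determines \(\tau_1\). So the underlying frame and all the sets \(\tau_\alpha\) are those of some \(Y_{t,s}\).

We check the assumptions of Lemma \ref{lem:signs}. As before, \(N>r\), and a subfamily with sum zero on a mark contains no \(y+\ell_j(t)\). For \(Z_1\), the other normal line bundles have degree \(-1\) on \(L_1\), or degrees \(-3,-2,-2,-4\) on \(C^s\). For every other mark there is at most one further member, and it is a divisor of \(S\) or \(B'\) with non-zero square. So the lemma applies.

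The sets \(\tau_\alpha\) contain all members of the frame of \(Y_{t,s}\) except one section of \(P_s\). A sign vector takes the same value on both sections, since they can be exchanged in any maximal cone. The last assertion now follows from Lemma \ref{lem:signvec}.
\end{proof}

For an index \(j\) with \(\ell_j(t)\cdot\Gamma=\kappa\), put
\[
Z(j)=\PP(\cO(\ell_j(t))|_\Gamma)\times\Theta^s\subset Y_{t,s}.
\]
Its dual class is
\[
\zeta=\theta w\,\Gamma\prod_{i\neq j}(y+\ell_i(t)).
\]
This class and the normal Chern classes are independent of \(t,s,j\), because over \(\Gamma\) they involve only \(c_1(E)\cdot\Gamma\) and \(\kappa\). The first factors of \(Z(j)\) and \(Z_1\) are disjoint exactly when \(j=r\). Together with \eqref{eq:meet} this gives
\begin{equation}\label{eq:gate}
Z(j)\cap Z_1=\emptyset\quad\Longleftrightarrow\quad s=0\ \text{ or }\ j=r.
\end{equation}

Place \(Z(j)\) in the first section of \(W\), the one which contains \(Z_1\). If it is disjoint from \(Z_1\), then it misses all centres, and we regard it as a submanifold of \(X_{t,s}\). Its class there is
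\[
\hat\zeta=\zeta\prod_{\beta\neq1}(h+m_\beta)\in R.
\]
The case \(s=0\) shows that \(e_1\hat\zeta=0\).

\begin{lemma}\label{lem:gate}
If \(X_{0,s}\) has an invariant submanifold \(Z\) with class \(\pm\hat\zeta\), then \(s=0\) and \(Z=Z(1)\).
\end{lemma}
\begin{proof}
The push-forward of \(\hat\zeta\) to \(W\) is non-zero, and \(Z\) maps onto its image \(\bar Z\subset W\) with connected fibres. So \(\bar Z\) is an invariant submanifold with class \(\pm\hat\zeta\). This class has the form \(v_\tau\prod_{\beta\in\Phi}(h+m_\beta)\) with \(|\Phi|<k\). Comparing coefficients in \(h\), we get \(v_\tau=\pm\zeta\) and \(\Phi=H-\{\gamma\}\), where \(\zeta(m_\gamma-m_1)=0\).

The class \(y\) has degree \(-\kappa\) on the first factor of \(Z(1)\). So \(y\zeta\neq0\), and \(\gamma=1\). Comparing coefficients in \(y\) and \(w\) in \(v_\tau=\pm\zeta\), we find that \(\bar Z=Z(j)\) for an index \(j\) with \(\ell_j(0)\cdot\Gamma=\kappa\). By \eqref{eq:kappa}, \(j=1\).

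Since \(\Gamma\neq L_1\), we have \(\bar Z\not\subset Z_1\). So \(Z\) is the strict transform of \(\bar Z\). If \(\bar Z\) met \(Z_1\), then \(\pm e_1\hat\zeta\) would be the class of a non-empty invariant submanifold, and hence non-zero. Thus they are disjoint, and \eqref{eq:gate} gives \(s=0\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
We apply Section \ref{sec:marks} a second time, now to \(X_{0,0}\). Let \(D\subset X_{t,s}\) be the invariant divisor which corresponds to the member \(y+\ell_1(t)\). Its class does not depend on \((t,s)\), because \(1\) is a constant index. Every \(\tau_\alpha\) contains at most \(r-2\) of the members \(y+\ell_j(t)\). So \(D\) meets all exceptional divisors, and it also meets all the other invariant divisors. Hence \(D\) has the same second Betti number as \(X_{t,s}\), and it is a full mark.

We mark \(Z(1)\) and as many copies of \(D\) as (M1) requires. The distinguished class is now \(x\), and \(\lambda\) is the degree on the first factor of \(Z(1)\). Then (M2) holds, since \(x\cdot\Gamma=1\). Condition (M3) is trivial, since only one mark is not full. We take the new integer \(N\) large enough for the inequality in Lemma \ref{lem:signs}. Let \(X_f\) be the marked blow-up. All these choices are effective.

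We check the other assumption of Lemma \ref{lem:signs}. The normal class of \(D\) is non-zero, since \(D\) is full. The normal line bundles of \(Z(1)\) in \(X_{0,0}\) have the classes
\[
\Gamma,\qquad y+\ell_j(0)\ \ (j\neq1),\qquad m_\beta-m_1\ \ (\beta\neq1),\qquad\theta,\qquad w,
\]
where the \(m_\beta\) belong to the first blow-up. Since \(\lambda(y)=-\kappa\), it follows from \eqref{eq:kappa} that \(\lambda\) is negative on all but the last two. It is zero on \(\theta\) and \(w\). On \(Z(1)\) we have \(w=-5\theta\neq0\). So no non-empty subfamily has sum zero.

By Theorem \ref{thm:marks} and Lemma \ref{lem:first}, every frame of \(H^*(X_f)\) has the frame of some \(X_{t,s}\) as its underlying frame. The members of the latter are distinct up to sign, so the copies of \(D\) determine their sets \(\tau_\alpha\). Lemmas \ref{lem:gate} and \ref{lem:signs} now give:
\begin{equation}\label{eq:unique}
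\text{if \(t=0\), then the frame is equivalent to that of \(X_f\).}
\end{equation}

Suppose that \(f\) has no zero. Then \(t=0\) is the only solution, and all frames are equivalent. This gives the assertion about quasitoric manifolds. The marks \(Z(1)\) and \(D\) are disjoint. By Lemmas \ref{lem:signvec} and \ref{lem:first}, all sign vectors of \(X_f\) are constant. Lemma \ref{lem:fan} completes the proof of (1).

Now suppose that \(f\) has a zero, and let \(t\neq0\) be a solution of \(F\). By \eqref{eq:kappa} and \eqref{eq:gate}, the manifold \(X_{t,1}\), with \(Z(r)\) and the copies of \(D\), is a second toric model of the same marks. Its marked blow-up \(X'\) is a projective toric manifold with \(H^*(X')=H^*(X_f)\).

Assume that there is a homotopy equivalence \(X'\to X_f\). It induces an automorphism \(g\) of the common ring. By Lemma \ref{lem:aut}, applied to both blow-ups, \(g\) is compatible with passing to underlying frames. By Lemma \ref{lem:decode}(2), it is \(\pm\mathrm{id}\) on \(H^2(\PP(E))\). So it takes the frame of \(X_f\) to a frame with \(t=0\). By \eqref{eq:unique}, \(g\) permutes the frame of \(X_f\) up to signs.

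Let \(w_1,w_2\) be the members of this frame which correspond to \(w\) and \(w+\mu+\hat\nu\). Their product is zero. So \(g^{-1}(w_1)\) and \(g^{-1}(w_2)\) are, up to sign, the classes of two disjoint divisors of \(X_f\). The sum of the corresponding line bundles has a nowhere vanishing section. The signs do not matter here, as they do not change the underlying real bundle. Pulling back, we obtain a nowhere vanishing section of \(\cO(w_1)\oplus\cO(w_2)\) over \(X'\).

Finally, embed \(B\) in \(B'\) as \(B\times\{1\}\). Lift it to the section \(\PP(\cO(\mu))\subset P_1\), on which \(w=-\mu\), and take the product with a point of \(\PP(E_t)\). The classes \(y\) and \(x\) vanish on this copy of \(B\). So the line bundles used in both marked blow-ups are trivial over it, and it has a lift to \(X'\) which avoids all exceptional divisors. On this lift \(w_1\) and \(w_2\) restrict to \(-\mu\) and \(\nu\). This contradicts Lemma \ref{lem:base}(1), and (2) is proved.
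\end{proof}

\section{Undecidability in a fixed dimension}\label{sec:undec}

It remains to combine the two theorems with the negative solution of Hilbert's tenth problem. By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, there is an integer polynomial \(p(a,t_1,\dots,t_m)\) such that no algorithm decides, given \(a\in\Z\), whether \(p(a,\cdot)\) has an integer zero.

\begin{corollary}\label{cor:undec}
There is an \(n_0\) such that for every \(n\geq n_0\) none of the following properties of a projective toric manifold \(X\) of complex dimension \(n\) can be decided by an algorithm from its fan:
\begin{enumerate}
\item \(X\) is cohomologically rigid.
\item Every toric manifold diffeomorphic to \(X\) is isomorphic to \(X\).
\item Up to isomorphism, only finitely many toric manifolds are diffeomorphic to \(X\).
\end{enumerate}
Statement (1) remains true if rigidity is defined by homotopy equivalence, diffeomorphism or isomorphism in place of homeomorphism.
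\end{corollary}
\begin{proof}
We may assume that \(t_m\) does not occur in \(p\). Let \(F_a\) be the system \eqref{eq:system} for \(p(t_*,t_1,\dots,t_m)\), where \(t_*\) is a further unknown, together with the equation \(t_*=a\). It has exactly one solution if \(p(a,\cdot)\) has no zero, and infinitely many otherwise.

The parameter \(a\) enters the block system of Lemma \ref{lem:blocks} only through the value of one block. So \(r\) and the numbers of marks can be chosen independently of \(a\), and they determine the dimensions of all our manifolds. One more copy of a full mark in the last blow-up raises the complex dimension by one. Hence every sufficiently large \(n\) is attained for all \(a\).

The proof of Theorem \ref{thm:rigid}, applied to \(F_a\), gives (1) and its variants. Theorem \ref{thm:univ}, applied to \(F_a\) and its known solution, gives (2) and (3).
\end{proof}

\begin{remark}
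By \cite{Mat}, one can write down a polynomial \(f\) for which ZFC proves that \(f\) has an integer zero exactly if ZFC is inconsistent. If ZFC is consistent, then the answer to Question \ref{q} for \(X_f\) is yes, but by G\"odel's second incompleteness theorem this cannot be proved in ZFC.
\end{remark}

\end{document}
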